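\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pp}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\JL}{JL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cInd}{c-Ind}
\newcommand{\bk}{\boldsymbol{\kappa}}
\newcommand{\bl}{\boldsymbol{\lambda}}
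\newcommand{\br}{\boldsymbol{\rho}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\se}{\mathsf{e}}

\title{The Jacquet--Langlands correspondence on extended types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We describe the local Jacquet--Langlands correspondence in terms of types, for every discrete series representation of every inner form of $\GL_n(F)$, with no restriction on~$n$ or on the non-archimedean local field~$F$. The correspondence commutes with reduction to level zero once the extensions of Heisenberg representations on the two sides are matched, and we give a closed formula for the matching. This determines the unramified twist left open by the description of the correspondence on inertial classes.
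\end{abstract}

\tableofcontents

\section{Introduction.}

Let $F$ be a non-archimedean local field of residue characteristic~$p$. The discrete series representations of $\GL_n(F)$ and of its inner forms have been classified by means of types, by Bushnell and Kutzko and by S\'echerre and Stevens, and a long-standing problem is to compute the Jacquet--Langlands correspondence in this language. On individual representations the answer is known in the following cases: level zero~\cite{SZ,BHzero}; essentially tame representations of parametric degree~$n$~\cite{BHtame}; simple supercuspidal representations~\cite{IT}; and totally ramified representations of parametric degree~$n$, when $n$ is a power of~$p$ and $p$ is odd~\cite{BHIII,BHwild}. For an arbitrary discrete series representation the best result is that of Dotto~\cite{Dotto}, building on~\cite{SSJL}, which gives the correspondence up to an unramified twist. In~\cite{BHwild} the case $p=2$ is set aside, and the cuspidal representations of parametric degree smaller than~$n$ are singled out as the more difficult part of the general problem. In this paper we determine the correspondence on all discrete series representations.

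\paragraph{}
Let $A=M_m(D)$, for $D$ a central division algebra of reduced degree~$d$ over~$F$. Put $n=md$, $G=A^\times$ and $H=\GL_n(F)$. The correspondence is the bijection~$\JL$ between the essentially square-integrable (discrete series) representations of~$G$ and of~$H$ for which
\begin{equation}\label{JLidentity}
(-1)^m\tr\pi(g)=(-1)^n\tr\JL(\pi)(g')
\end{equation}
whenever $g$ and~$g'$ are regular semisimple and have the same reduced characteristic polynomial.

Every discrete series representation contains a simple character, attached to an element~$\beta$ that generates a field $E=F[\beta]$. We fix such a character together with all its transfers, and we write $B=B_G$ and~$B_H$ for the commutants of~$E$ in the two algebras. Each $E$-pure lattice sequence gives groups $H^1\subseteq J^1\subseteq\bJ$, a character~$\theta$ of~$H^1$, a Heisenberg representation~$\eta$ of~$J^1$, and the pro-unipotent radical $U^1=J^1\cap B^\times$ of a parahoric subgroup of~$B^\times$. Chinello~\cite{Chinello} has shown that the Hecke algebra of~$\eta$ is isomorphic to that of~$U^1$ in~$B^\times$ when the parahoric is maximal. We call a support-preserving isomorphism a \emph{framing} of~$G$. A framing yields a bijection $\pi\mapsto\pi^\flat$ from the discrete series representations of~$G$ containing one of the characters~$\theta$ to the level zero discrete series representations of~$B^\times$. It also yields extensions~$\bk$ of~$\eta$ to~$\bJ$ such that
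\[
\pi^\theta\cong\bk\otimes(\pi^\flat)^{U^1}.
\]
On cuspidal representations the bijection is $\cInd(\bk\otimes\br)\mapsto\cInd\br$. The framings form a torsor under the tame characters of~$E^\times$, and to choose one is the same as to choose an extension to~$\bJ$ of a $\beta$-extension, at a minimal parahoric.

\paragraph{}
Our first result reduces the correspondence to level zero, where it is given explicitly in~\cite{SZ,BHzero}.

\begin{thmintro}(Theorem~\ref{commutes}.)
For every framing of~$G$ there is a unique framing of~$H$ such that
\[
\JL(\pi)^\flat\cong\JL(\pi^\flat)
\]
for all discrete series representations~$\pi$ of~$G$ containing one of the characters~$\theta$.
\end{thmintro}

We say that these two framings are \emph{matched}. Our second result computes the matching. Let $L/E$ be a field extension with $[L:F]=n$, let $x$ be a uniformizer of~$L$, and let $K$ be the maximal unramified extension of~$F$ in~$L$. An $E$-embedding of~$L$ in~$A$ singles out a lattice sequence. The roots of unity $\mu\subset L^\times$ of order prime to~$p$ act on $V=J^1/H^1$, and we write $V_\perp$ for the complement of~$V^\mu$ and $\ell$ for the length of an $\bF_p[\mu]$-module. For $g\in xJ^1$ put
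\begin{equation}\label{deftau}
\tau_G(g)=(-1)^{m(e(L/F)-e(L/E))+\ell((x-1)V_\perp)}\,|V^x|^{-1/2}\tr\bk(g),
\end{equation}
and define $\tau_H$ in the same way. We restrict these functions to the elements that commute with~$K$, where they are still not identically zero. The conjugacy classes of such elements in~$G$ and in~$H$, under the respective groups~$J^1$ of the commutant of~$K$, are in canonical bijection: two of them correspond if they become conjugate after unramified base change. We call their elements \emph{related over~$K$}. For instance, $x$ is related to~$x$.

\begin{thmintro}(Theorem~\ref{formula}.)
Two framings of~$G$ and~$H$ are matched if and only if
\[
\tau_G(g)=\tau_H(g')
\]
for all $(L,x)$ and all $g,g'$ related over~$K$. It is enough to check this for $L/E$ totally ramified.
\end{thmintro}

Together these theorems compute $\JL(\pi)$ from the type-theoretic data of~$\pi$; see corollaries~\ref{cuspidal} and~\ref{totallyramified}. The first theorem contains the invariance of endo-classes proved in~\cite{SSJL,Dotto}. We use neither that result nor modular representation theory.

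\paragraph{}
The proof starts from the case in which the residue degree of~$L/F$ divides~$m$. Then the Frobenius automorphisms defining $G$ and~$H$ differ by conjugation by a power of~$x$. This conjugation fixes every conjugacy class in the coset~$xJ^1$, so Lang's theorem matches the classes of the two groups, and~\eqref{JLidentity} becomes an identity between traces on types. Comparing inner forms over the completed maximal unramified extension is the method of Bushnell and Henniart~\cite{BHIII,BHwild}. They apply it to one-dimensional inducing data, which need not exist for $p=2$; we match conjugacy classes instead, in the manner of Shintani~\cite{Shintani}. The divisibility condition can always be achieved by passing to $\GL_{am}(D)$ and to generalized Steinberg representations, a passage used for other purposes in~\cite{SSJL,Dotto}. This gives the first theorem. To return to~$G$ we compute the effect of the passage on~$\bk$, in proposition~\ref{cyclic}. The result involves a quadratic Gauss sum, whose sign is an invariant of the kind studied in~\cite{BF,Gerardin}.

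\paragraph{}
As in the works cited above, the existence of the correspondence is an input. We do not obtain a local proof of it.

\subsection{Notation and conventions.}
We write $\fo_F$, $\fp_F$, $\varpi_F$ and~$\mathbf f$ for the ring of integers of~$F$, its maximal ideal, a uniformizer and the residue field, and we put $q=|\mathbf f|$. The same notation is used for other fields. The completed maximal unramified extension of~$F$ is~$\breve F$, and a breve denotes base change to it. A character of~$E^\times$ is \emph{tame} if it is trivial on $1+\fp_E$.

Representations are smooth and complex. We write $\pi^\theta$ for an isotypic subspace, $\Pi_N$ for an unnormalized Jacquet module, $\St$ for the Steinberg representation, and $\nu$ for the absolute value of the reduced norm. The notation $X\sim Y$ means that $X$ is a positive real multiple of~$Y$.

If the Hasse invariant of~$A$ is $\alpha/n$, then $m=\gcd(\alpha,n)$, and the commutant of a subfield of degree~$n/n_1$ has invariant~$\alpha/n_1$. In particular $B_G\cong M_{m'}(D')$ and $B_H\cong M_{n'}(E)$, with $n'=n/[E:F]$ and $m'=\gcd(\alpha,n')$.

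Given $a\geq1$, a hat denotes objects attached to $\hat A=M_a(A)$. We write $M=G^a$ for the block diagonal subgroup of~$\hat G$, and $P=MN$ and $\bar P=M\bar N$ for the upper and lower block triangular subgroups.

\section{Simple characters.}\label{sec:simple}
In this section we state the results we need from the literature, and prove three lemmas on Heisenberg groups.

\paragraph{Lattice sequences.}
We fix a potential simple character supported by a simple pair $(0,\beta)$, in the sense of~\cite[Section~1]{BSS}, such that the degree of $E=F[\beta]$ divides~$n$. We allow $\beta=0$, which is the case of level zero. Lattice sequences are taken up to affine equivalence and regarded as lattice functions $t\mapsto\Lambda(t)$. An $E$-pure sequence~$\Lambda$ defines a filtration $\fP_t(\Lambda)$ of~$A$, congruence subgroups~$U^k(\Lambda)$, a normalizer~$\fK(\Lambda)$, and hereditary orders $\fA_\Lambda$ and $\fB_\Lambda=\fA_\Lambda\cap B$. It also defines groups
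\[
H^1_\Lambda=1+\fh^1_\Lambda,\qquad J^1_\Lambda=1+\fj^1_\Lambda,\qquad U^1_\Lambda=U^1(\fB_\Lambda),\qquad \bJ_\Lambda=(\fK(\Lambda)\cap B^\times)J^1_\Lambda,
\]
and a simple character~$\theta_\Lambda$ of~$H^1_\Lambda$. All of these are equivariant under~$B^\times$. We omit~$\Lambda$ when it is clear. Every discrete series representation of~$G$ contains some~$\theta_\Lambda$, for a suitable choice of potential simple character~\cite{SecIII,SSIV}.

A \emph{test pair} $(L,x)$ consists of a field extension $L/E$ with $[L:F]=n$ and a uniformizer~$x$ of~$L$. The field~$L$ embeds in~$B$, uniquely up to conjugacy, and there is a unique $L$-pure lattice sequence~\cite{BL}. In the presence of a test pair, $\Lambda$ always denotes this sequence, $K$ is the maximal unramified extension of~$F$ in~$L$, and $\mu$ is the group of roots of unity in~$L$ of order prime to~$p$.

\paragraph{Standard properties.}
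The following facts are found in~\cite{BK,SecI,SecII,SecIII,SSIV,SSVI}; see also~\cite[Section~2]{MS}.

\begin{itemize}
\item[(T1)] The group $\bJ$ normalizes~$\theta$. The quotient $V=J^1/H^1\cong\fj^1/\fh^1$ is an $\mathbf f$-vector space, on which $\langle u,v\rangle=\theta(uvu^{-1}v^{-1})$ is nondegenerate. There is a unique irreducible representation~$\eta$ of~$J^1$ containing~$\theta$. Its intertwining is $J^1B^\times J^1$, the intertwining spaces have dimension one, and $J^1bJ^1\cap B^\times=U^1bU^1$ for $b\in B^\times$.

\item[(T2)] For $y\in\bQ^a$ let $\Lambda_y(t)=\bigoplus_i\Lambda(t-y_i)$, a lattice sequence for~$\hat A$, and index its invariants by~$y$. The inductive definitions, with approximations of~$\beta$ taken in~$A$, give subalgebras $B_k\subseteq A$ and numbers $t_k>0$ such that the $(i,j)$ blocks of $\fj^1_y$ and~$\fh^1_y$ are $\fj(y_j-y_i)$ and $\fh(y_j-y_i)$, where
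\[
\fj(u)=(B\cap\fP_{u+})+\sum_k(B_k\cap\fP_{u+t_k}),\qquad \fh(u)=\bigcup_{u'>u}\fj(u').
\]
The character $\theta_y$ is $\theta^{\otimes a}$ on $H^1_y\cap M$ and is trivial on the off-diagonal root subgroups of~$H^1_y$. We have $V_y=V_M\perp(V_N\oplus V_{\bar N})$, with $V_M=V^a$ and with $V_N$, $V_{\bar N}$ totally isotropic. The invariants of $J^1_y\cap N$ in~$\eta_y$ form a representation $\eta_P$ of $J^1_P=H^1_y(J^1_y\cap P)$, which restricts to~$\eta^{\otimes a}$ on $(J^1)^a$ and induces to~$\eta_y$.

\item[(T3)] Suppose that $\fB_\Lambda\subseteq\fB_{\Lambda'}$ and that $\kappa$ is a $\beta$-extension of~$\theta_{\Lambda'}$. Then $\eta_\Lambda$ and $\kappa|U^1_\Lambda J^1_{\Lambda'}$ have isomorphic compact inductions to~$G$, by an isomorphism which matches the Hecke operators supported on the double coset of each $b\in B^\times$. (If $\fA_\Lambda\subseteq\fA_{\Lambda'}$, the inductions to $U^1(\Lambda)$ are already isomorphic, and supports are matched by the simple intersection property. The general case follows on subdividing the segment from $\Lambda$ to~$\Lambda'$.)

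\item[(T4)] \cite[Sections~3.2--3.3, Th\'eor\`eme~3.53]{SecI}. Let $\Lambda$ be a chain, and let $F'/F$ be a sufficiently large finite unramified extension. The lattices $\fh^1\otimes\fo_{F'}$ and $\fj^1\otimes\fo_{F'}$ depend only on~$\beta$ and on the filtered algebra $A\otimes F'$. The character~$\theta$ is the restriction of a quasi-simple character~$\tilde\theta$ of $1+\fh^1\otimes\fo_{F'}$. This character is normalized by~$\bJ$ and by $1+\fj^1\otimes\fo_{F'}$, and is trivial on the congruence subgroups of level greater than that of~$\beta$. Restriction commutes with transfer. Hence, if two algebras become isomorphic over~$F'$ compatibly with~$\beta$ and with the filtrations, their characters~$\theta$ are restrictions of a single~$\tilde\theta$.

\item[(T5)] \cite[Sections~5--6]{BSS}. Let $(L,x)$ be a test pair and let $G_K$ be the centralizer of~$K$. The restriction of~$\theta$ to $H^1\cap G_K$ is a simple character over~$K$ attached to~$\beta$, with groups $H^1\cap G_K$ and $J^1_K=J^1\cap G_K$. This interior lifting commutes with transfer.
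\end{itemize}

\paragraph{Discrete series.}
If $\pi$ is the discrete series representation of~$G$ attached to a segment, we write $\St_a(\pi)$ for the representation of~$\hat G$ attached to the segment with the same centre and $a$ times the length. We use the following facts.

\begin{itemize}
\item[(D1)] \cite{Zelevinsky,Tadic}. A discrete series representation~$\Pi$ of~$\hat G$ has $\Pi_N\neq0$ if and only if $\Pi=\St_a(\pi)$ for some~$\pi$. In that case $\Pi_N\cong\pi\nu^{s_1}\otimes\dots\otimes\pi\nu^{s_a}$, for real numbers~$s_i$ with sum zero.
\item[(D2)] \cite{DKV,Bad02,Bad07,SZ}. The correspondence satisfies~\eqref{JLidentity} on all matching regular semisimple elements. It commutes with~$\St_a$, preserves central characters and Steinberg representations, and restricts to a bijection in level zero.
\item[(D3)] Characters of irreducible representations of~$G$ are locally integrable. This is due to Harish-Chandra in characteristic zero, and to~\cite{Lem96,Lem04} in general.
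\end{itemize}

\paragraph{Symplectic invariants.}
Fix a test pair $(L,x)$. Let $\cC_G$ be the space of functions $t:xJ^1\to\bC$ that are invariant under conjugation by~$J^1$ and satisfy $t(gh)=t(g)\theta(h)$ for $h\in H^1$.

\begin{lemma}\label{line}
The space $\cC_G$ is a line, spanned by the trace of any extension~$\bk$ of~$\eta$ to~$L^\times J^1$. The nonzero values of this trace on~$xJ^1$ have absolute value $|V^x|^{1/2}|\bk(\varpi_F)|^{1/e(L/F)}$.
\end{lemma}
\begin{proof}
A function with the stated equivariance under~$H^1$ is $g\mapsto\tr(\bk(g)X)$ for a unique $X\in\End(\eta)$, and it is invariant under conjugation exactly when $X$ is scalar. For the second claim we can twist~$\bk$ so that it is unitary. The operators~$\eta(v)$, for $v$ in a set of representatives of~$V$, form a basis of~$\End(\eta)$. Computing the trace of~$\ad\bk(g)$ in this basis, we find that $|\tr\bk(g)|^2$ is the sum of the character $v\mapsto\theta(gvg^{-1}v^{-1})$ over~$V^x$.
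\end{proof}

Since $\mu$ has order prime to~$p$, we have $V=V^\mu\perp V_\perp$, and $J^1_K$ maps onto~$V^\mu$. A $\mu$-invariant character of a subquotient of~$V_\perp$ is trivial. Let $Q_\perp$ be the preimage of~$V_\perp$ in $J^1/\ker\theta$; it commutes with the image of~$J^1_K$. The character $v\mapsto\theta(x^{-1}vxv^{-1})$ of~$V_\perp^x$ is $\mu$-invariant, so $x$ centralizes the preimage of~$V_\perp^x$. We can therefore define a $\mu$-invariant function~$\phi$ on~$Q_\perp$ by
\[
\phi(x^{-1}vxv^{-1}h)=\theta(h)\qquad(v\in Q_\perp,\ h\in H^1),
\]
and $\phi=0$ elsewhere. Its support is the preimage of $(x^{-1}-1)V_\perp$. If $u,u'$ lie in the support and $u$ has image $(x^{-1}-1)v$, then expanding the commutator of~$x$ with a product gives
\begin{equation}\label{polar}
\phi(uu')=\phi(u)\phi(u')\langle u',v\rangle.
\end{equation}

\begin{lemma}\label{restriction}
For $t\in\cC_G$, $g\in xJ^1_K$ and $u\in Q_\perp$ we have $t(gu)=t(g)\phi(u)$. Hence restriction is an isomorphism $\res:\cC_G\to\cC_{G_K}$.
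\end{lemma}
\begin{proof}
For $v\in Q_\perp$ we have $vgv^{-1}=g\cdot x^{-1}vxv^{-1}$, which gives the formula on the support of~$\phi$. In~$V_\perp$, the subspace $(x^{-1}-1)V_\perp$ is the orthogonal of~$V_\perp^x$. So for $u$ outside the support there is $v\in Q_\perp$ commuting with~$x$ such that $\langle v,u\rangle\neq1$. Then $t(gu)=t(vguv^{-1})=\langle v,u\rangle t(gu)$, and $t(gu)=0$. Thus $\res$ is an injective map between lines.
\end{proof}

The characters of~$\mu$ occurring in $\breve A$, hence in $V\otimes\overline{\mathbf f}$, have the form $\zeta\mapsto\zeta^{q^i-q^j}$. Such a character is trivial or has order at least $q+1$. So the next lemma applies to the submodules of any of our spaces~$V_\perp$.

\begin{lemma}\label{gauss}
Let $X$ be a finite $\bF_p[\mu]$-module with no composition factor on which $\mu$ acts through~$\{\pm1\}$. Let $\phi:X\to\bC^\times$ be a $\mu$-invariant function such that $b(u,u')=\phi(u+u')/\phi(u)\phi(u')$ is bimultiplicative, with radical~$R$. Then
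\[
\sum_{u\in X}\phi(u)\sim(-1)^{\ell(X/R)}.
\]
\end{lemma}
\begin{proof}
On a totally isotropic submodule~$Y$ the function~$\phi$ is an invariant character, so it is trivial, and the sum equals $|Y|\sum_{Y^\perp/Y}\phi$. Taking $Y=R$, we may assume that $R=0$. Then $\ell(Y^\perp/Y)=\ell(X)-2\ell(Y)$, so by induction we may assume that there is no nonzero~$Y$. Now $X$ is an orthogonal sum of simple modules, and we may assume that it is simple.

Identify $X$ with the field generated by the image of~$\mu$. The adjoint involution $u\mapsto\bar u$ of~$b$ inverts that image, so it is nontrivial. Let $\bF_{q_0}$ be its fixed field and $\psi$ a nontrivial character of~$\bF_p$. Then $b(u,u')=\psi(\Tr_{X/\bF_p}(cu\bar u'))$, and $c\in\bF_{q_0}^\times$ because $b$ is symmetric. The quotient of~$\phi$ by $u\mapsto\psi(\Tr_{\bF_{q_0}/\bF_p}(cu\bar u))$ is an invariant character, so it is trivial. The sum is therefore $1-(q_0+1)=-q_0$.
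\end{proof}

\section{Reduction to level zero.}\label{sec:reduction}
This section constructs the parametrization of discrete series representations that we use, and studies how it varies with the size of the group. The Jacquet--Langlands correspondence plays no part in it.

\subsection{Framings.}
Fix a lattice sequence $\Lambda_0$ for which $\fB_0=\fB_{\Lambda_0}$ is maximal, and index its invariants by~$0$. We normalize the Hecke algebra $\cH(G,\eta)$ so that it acts on $\Hom_{J^1}(\eta,\pi)$ on the left. We write $[b]$ for the characteristic function of $U^1bU^1$ in $\cH(B^\times,U^1)$.

\begin{defn}
A \emph{framing} of~$G$ is an algebra isomorphism $\Phi:\cH(B^\times,U^1_0)\to\cH(G,\eta_0)$ such that $\Phi[b]$ has support $J^1_0bJ^1_0$ for all $b\in B^\times$.
\end{defn}

\begin{pp}\label{torsor}
Framings exist. The tame characters $\xi$ of~$E^\times$ act simply transitively on them, by $(\xi\Phi)[b]=\xi(\Nrd b)\Phi[b]$.
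\end{pp}
\begin{proof}
Starting from a $\beta$-extension, Chinello~\cite[Section~3]{Chinello} constructs an isomorphism with the required property on generators. These are the elements of~$\fB_0^\times$, on which it is given by the $\beta$-extension, and the matrices $\diag(1,\dots,1,\varpi_{D'},\dots,\varpi_{D'})$. For dominant diagonal matrices we have $[b][b']=[bb']$ and $J^1_0bJ^1_0b'J^1_0=J^1_0bb'J^1_0$, so the property holds for all~$b$ by the Cartan decomposition.

By (T1), two framings differ by an automorphism $[b]\mapsto c(b)[b]$. Since $[bb']$ occurs in $[b][b']$, the function~$c$ is a character of~$B^\times$ trivial on~$U^1_0$. So it is $\xi\circ\Nrd$ for a unique tame~$\xi$.
\end{proof}

Fix a framing. For an irreducible representation~$\pi$ of~$G$ containing~$\theta_0$, let $\pi^\flat$ be the irreducible representation of~$B^\times$ whose module of $U^1_0$-invariants is $\Hom_{J^1_0}(\eta_0,\pi)$. This is a bijection onto the irreducible level zero representations of~$B^\times$, and $(\pi\nu^s)^\flat=\pi^\flat\nu^s$. For the other irreducible~$\pi$ we put $\pi^\flat=0$.

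\begin{pp}\label{extension}
For every $E$-pure $\Lambda$ there is a unique extension $\bk_\Lambda$ of~$\eta_\Lambda$ to~$\bJ_\Lambda$ such that, for all irreducible~$\pi$,
\begin{equation}\label{factorization}
\pi^{\theta_\Lambda}\cong\bk_\Lambda\otimes(\pi^\flat)^{U^1_\Lambda}
\end{equation}
as representations of~$\bJ_\Lambda$. Replacing $\Phi$ by $\xi\Phi$ twists $\bk_\Lambda$ by $\xi^{-1}\circ\Nrd$.
\end{pp}
\begin{proof}
Uniqueness and the last claim follow by taking $\pi^\flat$ to be a character. Suppose we have a support-preserving isomorphism $\Phi_\Lambda:\cH(B^\times,U^1_\Lambda)\to\cH(G,\eta_\Lambda)$ under which $\Hom(\eta_\Lambda,\pi)\cong(\pi^\flat)^{U^1_\Lambda}$ for all~$\pi$. An element $b\in\bJ_\Lambda\cap B^\times$ acts on $\pi^{\theta_\Lambda}=\eta_\Lambda\otimes\Hom(\eta_\Lambda,\pi)$ as $\bk_\Lambda(b)\otimes\Phi_\Lambda[b]$, for an operator $\bk_\Lambda(b)$ independent of~$\pi$. These operators define the required extension.

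This settles the case $\Lambda=\Lambda_0$, and by the proof of proposition~\ref{torsor} the restriction $\kappa$ of $\bk_0$ to $\fB_0^\times J^1_0$ is a $\beta$-extension. In general we can conjugate~$\Lambda$ so that $\fB_\Lambda\subseteq\fB_0$. Let $\se\in\cH(B^\times,U^1_0)$ be the idempotent of~$U^1_\Lambda$. Then $\Phi(\se)$ cuts out the multiplicity space of $\kappa|U^1_\Lambda J^1_0$. So $\Phi$ maps $\se\cH(B^\times,U^1_0)\se=\cH(B^\times,U^1_\Lambda)$ onto the Hecke algebra of this representation, preserving supports, and (T3) gives~$\Phi_\Lambda$.
\end{proof}

\begin{rk}\label{explicitframing}
The restriction of $\bk_\Lambda$ to $\fB_\Lambda^\times J^1_\Lambda$ is the transfer of the $\beta$-extension~$\kappa$. If $\Lambda$ comes from a test pair with $L/E$ totally ramified, then $\fB_\Lambda$ is minimal and $\Nrd$ maps $\bJ_\Lambda\cap B^\times$ onto~$E^\times$. So $\Phi\mapsto\bk_\Lambda$ is then a bijection from framings to extensions to~$\bJ_\Lambda$ of $\beta$-extensions.

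If $\cInd_{\fK(\fB_0)}^{B^\times}\br$ is an irreducible cuspidal representation of level zero, with $\br$ trivial on~$U^1_0$, then $\bk_0\otimes\br$ is induced from an extended maximal simple type. Its compact induction to~$G$ is therefore irreducible, and all cuspidal representations containing~$\theta_0$ arise in this way~\cite{SecIII,SSIV}. By~\eqref{factorization} we have $(\cInd\bk_0\otimes\br)^\flat=\cInd\br$.
\end{rk}

\begin{pp}\label{discrete}
If $\pi^\flat\neq0$, then $\pi$ is a discrete series representation if and only if $\pi^\flat$ is.
\end{pp}
\begin{proof}
Compare~\cite[Section~7.7]{BK}. Each Hecke algebra has a standard involution~$*$ and an inner product, for which $\|f\|^2$ is the coefficient of the identity in~$f^*f$. The map $f\mapsto\Phi(f^*)^*$ is a framing, so it equals~$\xi\Phi$ for some~$\xi$. The coefficient of the identity in $\Phi[b^{-1}]\Phi[b]$ is positive, so $\xi$ is positive. Replacing $\Phi$ by~$\xi^{1/2}\Phi$, which twists $\pi^\flat$ by a power of~$\nu$, we may assume that $\Phi$ commutes with~$*$. It is then an isometry.

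Twist $\pi$ so that its central character is unitary; the same then holds for~$\pi^\flat$. On either side, square-integrability modulo the centre is equivalent to the convergence of $\sum_f|\langle fv,v^\vee\rangle|^2$. Here $v$ and~$v^\vee$ are nonzero vectors in the Hecke module and its dual, and $f$ runs over one unit vector for each double coset modulo~$\varpi_F^\bZ$. The two sums are equal.
\end{proof}

\subsection{Compatible framings.}
Fix $a\geq1$ and define framings of~$\hat G$ using $\hat\Lambda_0=\Lambda_0^{\oplus a}$. Put $B_M^\times=(B^\times)^a$, $U^1_M=(U^1_0)^a$ and $N_B=N\cap\hat B^\times$.

\begin{pp}\label{jacquet}
There is a bijection $\hat\Phi\mapsto\Phi$ from framings of~$\hat G$ to framings of~$G$ with the following property. For certain real numbers~$c_i$ with sum zero, and for all irreducible representations~$\Pi$ of~$\hat G$, the isomorphism $\Phi^{\otimes a}$ identifies
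\[
\Hom_{(J^1_0)^a}(\eta_0^{\otimes a},\Pi_N)\qquad\text{with}\qquad\big((\Pi^\flat)_{N_B}\otimes(\nu^{c_1}\otimes\dots\otimes\nu^{c_a})\big)^{U^1_M}.
\]
\end{pp}
\begin{proof}
By (T2) we can identify $\cH(\hat G,\hat\eta_0)$ with $\cH(\hat G,\eta_P)$. Let $\Delta$ be the monoid of $b\in B_M^\times$ such that $b$ contracts $J^1_P\cap N$ and $b^{-1}$ contracts $J^1_P\cap\bar N$. It contains a strongly positive element~$z$ of the centre of~$M$, and $B_M^\times=\bigcup_kz^{-k}\Delta$.

We apply Jacquet's lemma in the form given in~\cite[Sections~6--7]{BKtypes}. The functions in $\cH(M,\eta_0^{\otimes a})$ supported on the double cosets of~$\Delta$ form a subalgebra, which embeds in $\cH(\hat G,\eta_P)$ preserving supports. The projection $\Hom(\eta_P,\Pi)\to\Hom(\eta_0^{\otimes a},\Pi_N)$ is equivariant for this subalgebra up to a positive character, and it identifies the target with the localization of the source at the operator supported on~$z$. The same statements hold for $\cH(B_M^\times,U^1_M)$ and $\cH(\hat B^\times,\hat U^1_0)$.

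Since $\hat\Phi$ preserves supports, it induces an isomorphism between the two subalgebras. After inverting~$z$ and twisting by a positive character, we obtain a support-preserving isomorphism
\[
\Phi_M:\cH(B_M^\times,U^1_M)\to\cH(M,\eta_0^{\otimes a})
\]
which identifies the Jacquet modules of $\Pi^\flat$ and~$\Pi$. It is a tensor product of framings $\Phi_1,\dots,\Phi_a$ of~$G$.

Now take $\Pi^\flat=\St$. By proposition~\ref{discrete} and (D1), we have $\Pi_N=\bigotimes_i\pi\nu^{s_i}$ for a single representation~$\pi$. So each $\Phi_i$ takes~$\pi$ to a twist of~$\St$ by a real power of~$\nu$. Twists of~$\St$ by distinct characters are distinct, so the $\Phi_i$ differ by real powers of~$\nu$. There is then a unique~$\Phi$ from which they differ by powers whose exponents sum to zero. The map $\hat\Phi\mapsto\Phi$ commutes with twisting by tame characters, so it is bijective.
\end{proof}

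We say that $\hat\Phi$ and~$\Phi$ are \emph{compatible}. Comparing Jacquet modules by means of (D1) and proposition~\ref{discrete} gives the following.

\begin{cor}\label{steinberg}
Take compatible framings. Let $\pi$ be a discrete series representation of~$G$, and $\sigma$ a level zero discrete series representation of~$B^\times$. Then $\pi^\flat=\sigma$ if and only if $\St_a(\pi)^\flat=\St_a(\sigma)$.\qed
\end{cor}

\subsection{Traces of compatible extensions.}\label{sec:cyclic}
Let $(L,x)$ be a test pair for~$G$, and normalize its lattice function by $x\Lambda(t)=\Lambda(t+1)$. For $g\in G$ put
\[
\hat g=\begin{pmatrix}0&1_{a-1}\\ g&0\end{pmatrix}\in\hat G.
\]
Then $\hat x^a=x$, so $\hat L=L[\hat x]$ is totally ramified of degree~$a$ over~$L$, and $(\hat L,\hat x)$ is a test pair for~$\hat G$ with the same $K$ and~$\mu$. Its lattice sequence is $\Lambda_{\hat z}$, where $\hat z_i=-i/a$. If $g\in xJ^1$ then $\hat g\in\hat x\hat J^1$. For $t\in\cC_{\hat G}$ define
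\[
(\cD_Gt)(g)=\int_{\hat J^1\cap N}t(\hat gu)\,du\qquad(g\in xJ^1),
\]
where, as always, the measure has total mass one.

\begin{pp}\label{cyclic}
For compatible framings we have $\cD_G(\tr\hat\bk)\sim\bk(-1)^{a-1}\tr\bk$. In particular $\cD_G$ is an isomorphism $\cC_{\hat G}\to\cC_G$.
\end{pp}
\begin{proof}
Let $\Pi$ be the representation of~$\hat G$ for which $\Pi^\flat$ is trivial. For $y\in\bQ^a$ put $\cV_y=\Pi^{\theta_y}$, and let $\se_y$ be the projector onto~$\cV_y$. By~\eqref{factorization} we have $\cV_y\cong\bk_y$. By proposition~\ref{jacquet} and~\eqref{factorization}, the $\theta^{\otimes a}$-isotypic part $\cV$ of~$\Pi_N$ is the twist of~$\bk^{\otimes a}$ by a positive character.

Let $S$ be the discrete set of real~$u$ such that the function~$\fj$ of (T2) jumps at $u$ or at~$-u$. The hyperplanes $y_j-y_i\in S$, for $i\neq j$, divide $\mathbb R^a$ into chambers. We call $y$ \emph{generic} if it lies in a chamber. In that case $J^1_y=(J^1)^aH^1_y$, so $\cV_y$ is irreducible under~$(J^1)^a$. The projection $\pr_P:\cV_y\to\cV$ is surjective by Jacquet's lemma, hence bijective. Conjugating by permutation matrices, we see that the same holds for every parabolic subgroup $P'=MN'$ in place of~$P$.

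Suppose that $y$ is generic and close to a point~$z$, with $y_j-y_i<z_j-z_i$ for all $i<j$. Then
\begin{equation}\label{perturb}
\cV_y=\cV_z^{\,J^1_z\cap N}.
\end{equation}
Indeed (T2) shows that the left side is contained in the right side, and that the latter is irreducible.

\begin{lemma}\label{flat}
For each~$P'$, the map $\pr_{P'}\circ(\pr_P|\cV_y)^{-1}$ is independent of the generic point~$y$, up to a positive scalar.
\end{lemma}
\begin{proof}
It suffices to compare points $y,y'$ in adjacent chambers. Then $\fh^1_y$ and~$\fh^1_{y'}$ differ in at most two opposite blocks, and we can assume that $\fh^1_{y'}$ has the larger $(i,j)$ block and the smaller $(j,i)$ block. If $N'$ contains the $(i,j)$ root group, the Iwahori decomposition shows that $\se_{y'}$ acts on~$\cV_y$ by averaging over $H^1_{y'}\cap N'$. So $\pr_{P'}\se_{y'}=\pr_{P'}$ on~$\cV_y$. If it does not, then in the same way $\pr_{P'}\se_y=\pr_{P'}$ on~$\cV_{y'}$.

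In particular $\se_{y'}:\cV_y\to\cV_{y'}$ and $\se_y:\cV_{y'}\to\cV_y$ are bijective, and their composite is a nonzero scalar by Schur's lemma. The groups $H^1_y$ and~$H^1_{y'}$ lie in a common compact subgroup. For an inner product invariant under it, $\se_y$ and~$\se_{y'}$ are orthogonal projectors, so the scalar is positive. Hence $\pr_{P'}\se_{y'}\sim\pr_{P'}$ on~$\cV_y$ for every~$P'$, and this implies the lemma.
\end{proof}

The wreath product $W=(L^\times J^1)\wr S_a\subset\hat G$ permutes the spaces~$\cV_y$ with $y$ generic. For $w\in W$ put
\[
R_y(w)=\pr_P\circ\,\Pi(w)\circ(\pr_P|\cV_y)^{-1}\in\GL(\cV).
\]
The map $\pr_P\circ\,\Pi(w)$ is $\pr_{w^{-1}Pw}$ followed by an isomorphism independent of~$y$. By lemma~\ref{flat}, the class $R(w)$ of~$R_y(w)$ modulo positive scalars is therefore independent of~$y$, and $R$ is a homomorphism. On $(L^\times J^1)^a$ it is~$\bk^{\otimes a}$. By Schur's lemma, a permutation matrix~$w$ acts by the corresponding permutation of the tensor factors times a scalar~$c(w)$. Thus $c$ is a character $S_a\to\bC^\times/\mathbb R_{>0}$.

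We compute $c$ on the transposition $s=(1\,2)$. Take $z$ with $z_1=z_2$ and on no other wall. Take $y$ as in~\eqref{perturb}, and $y'$ close to~$z$ on the other side of the wall. We write $2\times2$ block matrices for elements of the upper left corner of~$\hat G$, and put $n(u)=\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$. Given $v'\in\cV_{y'}\subseteq\cV_z$, the vector $v=\int_{\fj^1}\Pi(n(u))v'\,du$ lies in~$\cV_y$ by~\eqref{perturb}, and $\pr_Pv=\pr_Pv'$. Since $\fh(u)$ contains $\fB+\fj^1$ for $u<0$, the space $\cV_y$ is fixed by~$n(1)$, and $\cV_{y'}$ is fixed by the lower unipotent matrices with entry in~$J^1$. In particular $v=\int_{J^1}\Pi(n(j))v'\,dj$. The identity
\[
s\,n(j)=\begin{pmatrix}1&j^{-1}\\0&1\end{pmatrix}\begin{pmatrix}-j^{-1}&0\\0&j\end{pmatrix}\begin{pmatrix}1&0\\j^{-1}&1\end{pmatrix}
\]
now gives
\[
\pr_P\Pi(s)v=\bk(-1)\int_{J^1}\big(\eta(j^{-1})\otimes\eta(j)\big)\,dj\cdot\pr_Pv.
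\]
By Schur orthogonality the integral is $(\dim\eta)^{-1}$ times the flip of the first two factors. So $c(s)=\bk(-1)$.

Finally, take $z=\hat z$ in~\eqref{perturb}. The average~$\se_N$ over $\hat J^1\cap N$ projects $\hat\bk=\cV_{\hat z}$ onto~$\cV_y$, and $\pr_P\se_N=\pr_P$. So $\cD_G(\tr\hat\bk)(g)=\tr(\se_N\hat\bk(\hat g)\se_N)=\tr R_y(\hat g)$. As $\hat g$ is the product of an $a$-cycle and $\diag(g,1,\dots,1)$, this is a positive multiple of $\bk(-1)^{a-1}\tr\bk(g)$. The multiple does not depend on $g\in xJ^1$, because $\pr_P$ commutes with~$(J^1)^a$.
\end{proof}

\section{The Jacquet--Langlands correspondence.}
We now compare $G$ with~$H$. A test pair is embedded in both algebras, and subscripts distinguish the two sets of invariants.

\subsection{A character formula.}
Let $(L,x)$ be a test pair such that
\begin{equation}\label{divisibility}
f(L/F)\ \text{divides}\ m.
\end{equation}
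Write $\Fr_G$ and~$\Fr_H$ for the Frobenius automorphisms of $\breve A_G$ and~$\breve A_H$.

\begin{lemma}\label{twist}
There are an integer~$r$ and an isomorphism of $\breve F$-algebras $\iota:\breve A_G\to\breve A_H$, equal to the identity on~$L$, under which $\Fr_G=\ad(x^r)\circ\Fr_H$. It identifies the filtrations, the lattices $\breve\fh^1$ and the lattices~$\breve\fj^1$ of the two algebras.
\end{lemma}
\begin{proof}
Both algebras are split, with simple module free of rank one over~$\breve L$. So there is an isomorphism which is the identity on~$L$, and under it $\Fr_G=\ad(b)\circ\Fr_H$ for some $b\in\breve L^\times$. The valuation of~$\det b$ is congruent to~$\pm\alpha$ modulo~$n$, so it is divisible by~$m$. As $\det x$ has valuation $f(L/F)$, there is~$r$ such that $\det(bx^{-r})$ is a unit. Frobenius permutes the factors of~$\breve L$ cyclically, so Lang's theorem gives $bx^{-r}=u^{-1}\Fr(u)$ for some $u\in\breve L^\times$. Composing the isomorphism with~$\ad(u)$ replaces $b$ by~$x^r$.

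The filtration of~$\breve A_H$ is stable under $\Fr_H$ and~$\ad(x)$, hence under~$\Fr_G$. By unramified descent it comes from an $L$-pure lattice sequence for~$A_G$, which is $\Lambda_G$ by uniqueness.

Isomorphisms that are the identity on~$L$ form a torsor under $\breve L^\times/\breve F^\times$, and one of them is defined over a finite unramified extension. By density we deduce the following.
\begin{equation}\label{approximate}
\parbox{0.85\textwidth}{For every~$k$ there is $u\in\breve L^\times\cap\breve U^k(\Lambda)$ such that $\ad(u)\circ\iota$ is defined over a finite unramified extension of~$F$.}
\end{equation}
The last claim now follows from (T4).
\end{proof}

We use $\iota$ to identify the two algebras, and put $\breve H^1=1+\breve\fh^1$ and $\breve J^1=1+\breve\fj^1$.

\begin{defn}
Elements $g\in xJ^1_G$ and $g'\in xJ^1_H$ are \emph{related} if they are conjugate under~$\breve J^1$ modulo $\breve U^k(\Lambda)$ for every~$k$.
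\end{defn}

Related elements have the same reduced characteristic polynomial.

\begin{pp}\label{classes}
Assume~\eqref{divisibility}.
\begin{enumerate}
\item Being related defines a measure-preserving bijection from the $J^1_G$-conjugacy classes in~$xJ^1_G$ to the $J^1_H$-conjugacy classes in~$xJ^1_H$.
\item The induced map on class functions takes $\cC_G$ onto~$\cC_H$.
\item The $\mathbf f[L^\times]$-modules $V_G$ and~$V_H$ are isomorphic.
\end{enumerate}
\end{pp}
\begin{proof}
We use the following form of Lang's theorem. Let $R$ be a nilpotent $\breve\fo_F$-algebra of finite length, with a Frobenius-semilinear automorphism~$\varphi$. Then $w\mapsto w\varphi(w)^{-1}$ is surjective on~$1+R$, and $(1+R)^\varphi$ has $q^{\operatorname{length}R}$ elements. This follows by filtering~$R$ from the case of a vector space over~$\overline{\mathbf f}$.

Fix a large~$k$ and work modulo $\breve U^k(\Lambda)$. The group $\Gamma=\breve J^1/\breve U^k(\Lambda)$ has the form $1+R$, and so does the image of~$\breve H^1$. So does the centralizer $Z(g)$ in~$\Gamma$ of any $g\in x\Gamma$, because the fixed points of~$\ad(g)$ form a subalgebra. It follows that a $\Gamma$-class in~$x\Gamma$ which is stable under~$\Fr_G$ contains exactly one conjugacy class of $xJ^1_G/U^k(\Lambda_G)$. The measure of this class is the inverse of $|Z(g)^{\Fr_G}|$, which depends only on the $\Gamma$-class. The same holds for~$H$, with the same measure.

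Now $\ad(x)$ fixes every $\Gamma$-class in~$x\Gamma$, since $x\in\Gamma g$ for every $g\in x\Gamma$. So $\Fr_G$ and~$\Fr_H$ have the same stable classes. This gives a measure-preserving bijection at level~$k$. These bijections are compatible as $k$ varies, and (1) follows in the limit by compactness.

For (2), let $g$ and $g'=y^{-1}gy$ be related, with $y\in\Gamma$, and put $\varphi=\ad(y)\Fr_H\ad(y)^{-1}$. Then $\Fr_G=\ad(c)\varphi$ with $c=x^r\Fr_H(y)y^{-1}$. Both automorphisms fix~$g$, so $c\in g^rZ(g)$. Replacing $y$ by~$wy$, for $w\in Z(g)$, replaces $c$ by $c\,\varphi(w)w^{-1}$. By Lang's theorem in~$Z(g)$ we may therefore assume that
\[
\Fr_G=\ad(g^r)\circ\varphi.
\]
Let $h'\in H^1_H$ and put $h''=yh'y^{-1}$. Then $gh''$ is fixed by~$\varphi$, and its $\breve H^1$-conjugacy class is stable under~$\ad(g)$. So this class is stable under~$\Fr_G$, and it contains a fixed point: there are $w\in\breve H^1$ and $h\in H^1_G$ with $wgh''w^{-1}=gh$. Thus $gh$ and~$g'h'$ correspond at level~$k$, and
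\[
h=(g^{-1}wg)(yh'y^{-1})w^{-1}.
\]
By~\eqref{approximate} we can regard this as an equation over a finite unramified extension~$F'$, over which (T4) provides a character~$\tilde\theta$ extending both $\theta_G$ and~$\theta_H$. Since $g$ and~$y$ normalize~$\tilde\theta$, we get $\theta_G(h)=\theta_H(h')$. So $\cC_G$ maps into~$\cC_H$, and both are lines.

For (3), both modules become $\breve\fj^1/\breve\fh^1$ over~$\overline{\mathbf f}$, and we apply the Noether--Deuring theorem.
\end{proof}

\begin{thm}\label{characterformula}
Assume~\eqref{divisibility}. For every discrete series representation~$\pi$ of~$G$ and all related $g,g'$, we have
\[
(-1)^m\tr\big(g\,|\,\pi^{\theta_G}\big)=(-1)^n\tr\big(g'\,|\,\JL(\pi)^{\theta_H}\big).
\]
\end{thm}
\begin{proof}
The function $g\mapsto\tr(g\,|\,\pi^\theta)$ belongs to~$\cC_G$. For $t\in\cC_G$, the operator $\int_{xJ^1}\overline{t(g)}\pi(g)\,dg$ factors through the projection onto~$\pi^\theta$. So by (D3)
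\[
\int_{xJ^1}\overline{t(g)}\,\tr(g\,|\,\pi^\theta)\,dg=\int_{xJ^1}\overline{t(g)}\,\tr\pi(g)\,dg.
\]
In other words, this function is the orthogonal projection to~$\cC_G$ of the character of~$\pi$ on~$xJ^1$. The same holds for~$\JL(\pi)$. The theorem follows from proposition~\ref{classes} and~\eqref{JLidentity}, as the regular semisimple elements have full measure.
\end{proof}

\paragraph{}
If $L/F$ is totally ramified, then \eqref{divisibility} holds and $\breve L^\times=x^\bZ\breve F^\times(1+\breve\fp_L)$. This group fixes every conjugacy class in~$x\Gamma$. So any isomorphism that is the identity on~$L$ can be used in place of~$\iota$ to define related elements, and the notion is canonical.

Now let $(L,x)$ be an arbitrary test pair. By (T5) it is also a test pair for the groups $G_K$ and~$H_K$ over~$K$, and $L/K$ is totally ramified. We say that $g\in xJ^1_{G,K}$ and $g'\in xJ^1_{H,K}$ are \emph{related over~$K$} if they are related for these groups. We write $T:\cC_{G_K}\to\cC_{H_K}$ for the resulting isomorphism.

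When \eqref{divisibility} holds, elements related over~$K$ are related. Indeed, the commutant of~$K$ in~$\breve A$ is a product indexed by the $F$-embeddings $K\to\breve F$. On each factor $\iota$ is an isomorphism that is the identity on~$L$, so $g$ and~$g'$ are conjugate in each factor.

\subsection{Results in level zero.}
For a test pair $(L,x)$ and a level zero representation~$\sigma$ of $B_G^\times$ or~$B_H^\times$, put $\chi_\sigma(x)=\tr(x\,|\,\sigma^{U^1})$. If \eqref{divisibility} holds then $f(L/E)$ divides~$m'$. So theorem~\ref{characterformula}, applied over~$E$ with $\beta=0$, gives
\begin{equation}\label{levelzeroidentity}
(-1)^{m'}\chi_\sigma(x)=(-1)^{n'}\chi_{\JL(\sigma)}(x)
\end{equation}
for level zero discrete series representations~$\sigma$ of~$B_G^\times$. For such a representation of $B_H^\times=\GL_{n'}(E)$, let $f(\sigma)$ be the integer such that $\sigma=\St_s(\sigma_0)$ with $\sigma_0$ a cuspidal representation of $\GL_{f(\sigma)}(E)$.

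\begin{lemma}\label{levelzero}
Let $\sigma$ be a level zero discrete series representation of $\GL_{n'}(E)$.
\begin{enumerate}
\item We have $\chi_\sigma(x)=0$ unless $f(\sigma)$ divides $f(L/E)$.
\item We have $\chi_{\St}(x)\neq0$ for every test pair.
\item The values $\chi_\sigma(x)$ on the test pairs with $f(L/E)=f(\sigma)$ are not all zero. They determine $\sigma$ among the representations with the same~$f(\sigma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $f=f(L/E)$ and $s=n'/f$, and let $\mathbf e_f$ be the residue field of~$L$. Then $\fB^\times/U^1=\GL_f(\mathbf e)^s$, and $\sigma^{U^1}$ is the space of level zero vectors in the Jacquet module of~$\sigma$ for $\GL_f(E)^s$. This gives~(1). In cases (2) and~(3) the space is $\rho^{\otimes s}$, where $\rho$ is respectively the Steinberg representation and a cuspidal representation of $\GL_f(\mathbf e)$. The standard generator of~$\fK(\fB)$, with $s$-th power~$\varpi_E$, acts by a nonzero multiple~$c$ of the cyclic shift. Hence
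\[
\chi_\sigma(x)=c\,\tr\rho(\zeta),
\]
where $\zeta\in\mathbf e_f^\times\subset\GL_f(\mathbf e)$ is the reduction of $x^s/\varpi_E$. Every element of~$\mathbf e_f^\times$ arises from some test pair. The Steinberg character does not vanish on semisimple elements, which gives~(2).

In case (3), the value at $\zeta=1$ is nonzero and determines~$c$, since all cuspidal representations of $\GL_f(\mathbf e)$ have the same dimension. If $\rho$ corresponds to the Galois orbit~$O$ of characters of~$\mathbf e_f^\times$, then by~\cite{Green} we have $\tr\rho(\zeta)=d(\zeta)\sum_{\psi\in O}\psi(\zeta)$, with $d(\zeta)\neq0$ independent of~$\rho$. So the values determine~$\rho$, and with it $\sigma$ up to a twist by an unramified character~$\xi$. Such a twist multiplies $c$ by $\xi(\varpi_E)^f$, and it fixes~$\sigma$ when this number is~$1$.
\end{proof}

\subsection{Proof of the main theorems.}
We say that framings of $G$ and~$H$ are \emph{matched} if $\JL$ takes the representation~$\pi$ with $\pi^\flat=\St$ to the representation~$\pi'$ with $\pi'^\flat=\St$. A framing of~$G$ is matched with at most one framing of~$H$. Theorem~\ref{commutes} will show that this definition agrees with the one in the introduction. For matched framings, comparing central characters gives
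\begin{equation}\label{central}
\bk_G|F^\times=\bk_H|F^\times.
\end{equation}
By corollary~\ref{steinberg} and (D2), framings of $G$ and~$H$ are matched if and only if the compatible framings of $\hat G$ and~$\hat H$ are.

\begin{pp}\label{divisiblecase}
Take matched framings and a test pair satisfying~\eqref{divisibility}. Then
\[
(-1)^{m+m'}\tr\bk_G(g)=(-1)^{n+n'}\tr\bk_H(g')
\]
for all related $g,g'$. Moreover $\chi_{\JL(\pi)^\flat}(x)=\chi_{\JL(\pi^\flat)}(x)$ for every discrete series representation~$\pi$ with $\pi^\flat\neq0$.
\end{pp}
\begin{proof}
By~\eqref{factorization}, theorem~\ref{characterformula} reads
\begin{equation}\label{combined}
(-1)^m\tr\bk_G(g)\,\chi_{\pi^\flat}(x)=(-1)^n\tr\bk_H(g')\,\chi_{\JL(\pi)^\flat}(x).
\end{equation}
Take $\pi^\flat=\St$ and divide by~\eqref{levelzeroidentity}, whose terms are nonzero by lemma~\ref{levelzero}. This gives the first claim. Substitute it in~\eqref{combined} for general~$\pi$, at a pair $g,g'$ with nonzero traces, and use~\eqref{levelzeroidentity} again. This gives the second.
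\end{proof}

\begin{thm}\label{commutes}
Every framing of~$G$ is matched with a unique framing of~$H$. For matched framings, $\JL(\pi)^\flat\cong\JL(\pi^\flat)$ for every discrete series representation~$\pi$ of~$G$ with $\pi^\flat\neq0$.
\end{thm}
\begin{proof}
Take $a=2n$ and give $\hat G$ the compatible framing. Every test pair for~$\hat G$ such that $f(L/E)$ divides~$n'$ satisfies~\eqref{divisibility}, because $f(L/F)$ then divides~$n$.

Equation~\eqref{combined} holds for an arbitrary framing of~$\hat H$. Apply it to the representation~$\Pi$ of~$\hat G$ with $\Pi^\flat=\St$, and to a test pair with $L/E$ totally ramified. The left side is not identically zero, by~\eqref{levelzeroidentity} and lemma~\ref{levelzero}. So $\JL(\Pi)^\flat$ is a nonzero discrete series representation, and $f(\JL(\Pi)^\flat)=1$. It is therefore a tame twist of~$\St$. After twisting, the framing of~$\hat H$ is matched with that of~$\hat G$. The compatible framing of~$H$ is then matched with that of~$G$.

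Now let $\pi^\flat\neq0$, and put
\[
\Pi=\St_a(\pi),\qquad\sigma=\JL(\Pi^\flat),\qquad\sigma'=\JL(\Pi)^\flat.
\]
By corollary~\ref{steinberg} and (D2) we have $\sigma=\St_a(\JL(\pi^\flat))$, so $f(\sigma)$ divides~$n'$. Proposition~\ref{divisiblecase} gives $\chi_\sigma(x)=\chi_{\sigma'}(x)$ whenever $f(L/E)$ divides~$n'$. By lemma~\ref{levelzero}, applied with $f(L/E)=f(\sigma)$, the representation~$\sigma'$ is nonzero and $f(\sigma')$ divides~$f(\sigma)$. Applied with $f(L/E)=f(\sigma')$, the lemma shows that $f(\sigma)=f(\sigma')$, and then that $\sigma\cong\sigma'$. Thus
\[
\St_a(\JL(\pi))^\flat\cong\St_a(\JL(\pi^\flat)),
\]
and we conclude by corollary~\ref{steinberg}.
\end{proof}

To compute the matching we have to remove the hypothesis~\eqref{divisibility} from the first part of proposition~\ref{divisiblecase}. We use the notation of section~\ref{sec:cyclic}, for an arbitrary test pair $(L,x)$.

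\begin{lemma}\label{sign}
As maps $\cC_{\hat G}\to\cC_{G_K}$, we have
\[
\res\circ\,\cD_G\sim(-1)^{\ell(\hat V_\perp)/a+\ell(\hat V_\perp^{\hat x})+\ell((x-1)V_\perp)}\;\cD_{G_K}\circ\res.
\]
\end{lemma}
\begin{proof}
Write $Y=\hat V_\perp=Y_M\oplus Y_N\oplus Y_{\bar N}$ and $Y_P=Y_M\oplus Y_N$, so that $Y_P$ is the orthogonal of~$Y_N$. By (T2), the image of $\hat J^1\cap N$ in $\hat J^1/\ker\hat\theta$ maps isomorphically onto $\hat V_N=\hat V_N^\mu\oplus Y_N$. We use this to view the function~$\phi$ attached to~$\hat x$ as a function on~$Y_N$. Lemma~\ref{restriction} then gives
\[
\res\circ\,\cD_G=\gamma\cdot\cD_{G_K}\circ\res,\qquad\gamma=|Y_N|^{-1}\sum_{u\in X}\phi(u),\qquad X=Y_N\cap(\hat x^{-1}-1)Y.
\]
By~\eqref{polar} and lemma~\ref{gauss} we have $\gamma\sim(-1)^{\ell(X)-\ell(R)}$, where $R$ consists of the elements $(\hat x^{-1}-1)v$ of~$X$ such that $v$ lies in $X^\perp=Y_P+Y^{\hat x}$. That is, $R=Y_N\cap(\hat x^{-1}-1)Y_P$.

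The element $\hat x$ commutes with~$\mu$ and permutes the blocks of~$Y$ by shifting both indices modulo~$a$. Every orbit of off-diagonal blocks meets~$\bar N$, so $Y_P\cap Y^{\hat x}=Y_M^{\hat x}\cong V_\perp^x$. Hence
\[
\ell(X)=\ell(Y)-\ell(Y_P+Y^{\hat x})=\ell(Y_N)-\ell(Y^{\hat x})+\ell(V_\perp^x).
\]
For $v_M\in Y_M$ and $v_N\in Y_N$, the vector $(\hat x^{-1}-1)(v_M+v_N)$ lies in~$Y_N$ exactly when $v_M$ is fixed by~$\hat x$ and $v_N\in\hat xY_N$. As $Y_N$ has no nonzero fixed vector, $R$ is isomorphic to $Y_N\cap\hat xY_N$. The quotient $Y_N/(Y_N\cap\hat xY_N)$ consists of one block from each off-diagonal orbit, so its length is $\ell(Y)/a-\ell(V_\perp)$. Altogether
\[
\ell(X)-\ell(R)=\ell(Y)/a-\ell(Y^{\hat x})-\big(\ell(V_\perp)-\ell(V_\perp^x)\big),
\]
and the term in brackets is $\ell((x-1)V_\perp)$.
\end{proof}

\begin{thm}\label{formula}
Define $\tau_G$ and~$\tau_H$ by~\eqref{deftau}. If the framings of $G$ and~$H$ are matched, then $\tau_G(g)=\tau_H(g')$ for every test pair $(L,x)$ and all $g,g'$ related over~$K$. Conversely, if this holds for the test pairs with $L/E$ totally ramified, then the framings are matched.
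\end{thm}
\begin{proof}
Take matched framings and a test pair. Put $e=e(L/F)$, $e'=e(L/E)$ and $\epsilon=(-1)^{m(e-e')}$. Take $a=2n$, so that $(\hat L,\hat x)$ satisfies~\eqref{divisibility}. Write $t_G=\tr\bk_G$ and $\hat t_G=\tr\hat\bk_G$, for the compatible framing of~$\hat G$, and similarly for~$H$. Since $a$ is even, proposition~\ref{divisiblecase} gives
\begin{equation}\label{big}
T\res\hat t_G=\res\hat t_H.
\end{equation}

We next show that
\begin{equation}\label{calibration}
T\circ\cD_{G_K}\sim\epsilon\,\cD_{H_K}\circ T.
\end{equation}
To do so, choose matched framings of $G_K$ and~$H_K$, by theorem~\ref{commutes} over~$K$. They need have no relation with the framings of $G$ and~$H$. Over~$K$ the hypothesis~\eqref{divisibility} holds for both $(L,x)$ and $(\hat L,\hat x)$. The integers $n,m,n',m'$ become $e$, $\gcd(\alpha,e)$, $e'$, $\gcd(\alpha,e')$. For any positive integer~$k$ we have $k+\gcd(\alpha,k)\equiv\alpha(k-1)$ modulo~$2$, so the sum of these four integers has the parity of $\alpha(e-e')$. If $e-e'$ is odd then $n$ is even, and $\alpha$ has the parity of~$m$. Proposition~\ref{divisiblecase} therefore gives
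\[
Tt_{G_K}=\epsilon\,t_{H_K},\qquad T\hat t_{G_K}=\hat t_{H_K}.
\]
Now \eqref{calibration} follows from proposition~\ref{cyclic} for $G_K$ and~$H_K$, because the signs $\bk(-1)$ agree by~\eqref{central}.

Let $\gamma_G$ and~$\gamma_H$ be the signs in lemma~\ref{sign}. By proposition~\ref{classes}(3) for $\hat G$ and~$\hat H$, the first two terms of their exponents agree. So
\[
\gamma_G\gamma_H=(-1)^{\ell((x-1)V_{G,\perp})+\ell((x-1)V_{H,\perp})}.
\]
Put $\omega=\bk_G(-1)=\bk_H(-1)$. Using proposition~\ref{cyclic}, lemma~\ref{sign}, \eqref{calibration} and~\eqref{big}, we find
\begin{align*}
T\res t_G&\sim\omega\,T\res\cD_G\hat t_G\sim\omega\gamma_G\,T\,\cD_{G_K}\res\hat t_G\\
&\sim\omega\gamma_G\epsilon\,\cD_{H_K}\res\hat t_H\sim\omega\gamma_G\gamma_H\epsilon\,\res\cD_H\hat t_H\sim\gamma_G\gamma_H\epsilon\,\res t_H.
\end{align*}
Since $n(e-e')$ is even, this says that $T\res\tau_G\sim\res\tau_H$. By lemma~\ref{line} and~\eqref{central}, the nonzero values of the two sides have the same absolute value. So they are equal.

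For the converse, any framing of~$H$ is the twist of the matched one by a tame character~$\xi$. The twist multiplies $\tau_H$ by $\xi(N_{L/E}x)^{-1}$, and $\res\tau_H\neq0$ by lemma~\ref{restriction}. As $(L,x)$ runs through the test pairs with $L/E$ totally ramified, $N_{L/E}x$ runs through all uniformizers of~$E$. So $\xi=1$.
\end{proof}

\begin{rk}
The proof shows that two test pairs whose norms generate $E^\times/(1+\fp_E)$ suffice to determine the matching. For each of them it suffices to compare one pair $g,g'$ with nonzero traces. If $\tr\bk_G(x)\neq0$ one can take $g=g'=x$. In general, finding such a pair is a computation modulo a fixed congruence subgroup.
\end{rk}

\paragraph{Conclusion.}
Every discrete series representation is $\St_a$ of a cuspidal one, and $\JL$ commutes with~$\St_a$. So the following statement, which combines theorem~\ref{commutes}, corollary~\ref{steinberg} and remark~\ref{explicitframing}, describes the whole correspondence in terms of inducing data.

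\begin{cor}\label{cuspidal}
Take matched framings. Let $\cInd\br$ be a level zero cuspidal representation of~$B_G^\times$, and write its transfer as $\St_s(\cInd\br')$, with $\cInd\br'$ a cuspidal representation of $\GL_{n'/s}(E)$. Then
\[
\JL\big(\cInd(\bk_G\otimes\br)\big)\cong\St_s\big(\cInd(\bk'\otimes\br')\big),
\]
where $\bk'$ comes from the framing of $\GL_{n/s}(F)$ compatible with that of~$H$.\qed
\end{cor}

Here $\br'$ is given by~\cite{SZ,BHzero}, and the framing of~$H$ by theorem~\ref{formula}. Proposition~\ref{cyclic} then determines the framing of $\GL_{n/s}(F)$ up to a positive twist, which is fixed by the equality $\bk'(\varpi_F)^s=\bk_H(\varpi_F)$ of central characters.

The formula is simplest in the totally ramified case, which for $n$ a power of an odd~$p$ is the subject of~\cite{BHwild}.

\begin{cor}\label{totallyramified}
Let $p$ be arbitrary and suppose that $E/F$ is totally ramified of degree~$n$. Let $\bl_G$ and~$\bl_H$ be extensions of the Heisenberg representations to $E^\times J^1_G$ and $E^\times J^1_H$. Then $\JL(\cInd\bl_G)\cong\cInd\bl_H$ if and only if
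\[
(-1)^m\tr\bl_G(g)=(-1)^n\tr\bl_H(g')
\]
for all uniformizers~$x$ of~$E$ and all related $g\in xJ^1_G$ and $g'\in xJ^1_H$.
\end{cor}
\begin{proof}
Here $B=E$, so each $\bl$ is the extension~$\bk$ of a unique framing, and $(\cInd\bl)^\flat$ is the trivial character, which is~$\St$. In theorem~\ref{formula} we have $K=F$ and $V_\perp=0$. We also have $|V_G^x|=|V_H^x|$ by proposition~\ref{classes}, and $m(n-1)\equiv n-m$ modulo~$2$.
\end{proof}

\end{document}
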